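% Claude. Autonomous unpublished manuscript
\input amstex
\documentstyle{amsppt}

\topmatter
\title On the instability of AdS space-time under smooth vacuum perturbations \endtitle

\abstract We show that the anti-de Sitter space-time of dimension $4+1$ is nonlinearly unstable in the $C^\infty$ topology, as a solution of the vacuum Einstein equations with the standard conformal infinity. There are initial data converging to those of AdS with all derivatives whose developments have arbitrarily large Kretschmann scalar. Data of size $\epsilon$ in any given Sobolev norm reach curvature $\epsilon^{-N}$ before the time $\epsilon^{-2-\gamma}$, for any $N$ and $\gamma>0$. The proof tunes the polarization of the lowest gravitational mode so that the perturbed space-time has an attracting light ray.
\endabstract
\endtopmatter

\document

\head 1. Introduction \endhead

The anti-de Sitter space-time plays the part of the vacuum state in the AdS/CFT correspondence, and several uniqueness theorems support this role. It was characterized among time-independent vacuum solutions without horizon by Boucher, Gibbons and Horowitz [BGH] in dimension $3+1$, by Wang [Wa] for spin static slices, and by Qing [Q], with no spin assumption, in space dimension up to $7$. These theorems lead to a dynamical question. The mass of a perturbation is conserved, so there is no strictly stationary state to which it can settle down (see Anderson [A]). Does it at least stay close to AdS? In 2006 Dafermos and Holzegel [DH1] conjectured that it does not, and that arbitrarily small vacuum perturbations can even form black holes.

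Bizo\'n and Rostworowski found numerically that smooth data of size $\epsilon$ develop large curvature in a time of order $\epsilon^{-2}$, for a scalar field [BR1] and in vacuum in dimension $4+1$ [BR2]. The resonant system behind this turbulence was studied in [BBGLL], [CEV], [BMR]. Moschidis proved black hole formation for null dust with an inner mirror [M1] and for massless Vlasov matter [M2]. His data are small in scale invariant norms of low regularity, which do not control the curvature. Kehle and Moschidis [KM] obtained growth of Sobolev norms for a nonlinear wave equation on a fixed Schwarzschild-AdS background. As far as we know, instability of AdS under perturbations that are small in $C^\infty$ has not been proved, either in vacuum or for a matter model. We prove it here in vacuum.

We write the AdS metric of dimension $4+1$ as
$$
g_{AdS}=\frac1{\cos^2x}(-dt^2+dx^2+\sin^2x\,d\sigma_0),\qquad 0\le x<\frac\pi2, \tag 1.1
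$$
with $d\sigma_0$ the unit round metric of $S^3$. A metric $g$ on $[0,T]\times R^4$ will be called asymptotically AdS if $\cos^2x\,g$ extends smoothly to $x=\pi/2$ and induces $-dt^2+d\sigma_0$ there. This is the boundary condition of [Q], and it is reflecting.

\proclaim{Theorem 1.1} There are smooth asymptotically AdS space-times $([0,t_j]\times R^4,g_j)$ with $Ric[g_j]=-4g_j$ such that

a) at $t=0$, the tensor $\cos^2x\,(g_j-g_{AdS})$ and its time derivative tend to zero in $C^\infty$ on the closed hemisphere $\{x\le\pi/2\}$;

b) the maximum of $R_{abcd}R^{abcd}[g_j]$ tends to infinity.
\endproclaim

The solutions have triaxial Bianchi IX symmetry. They are described by a state $u(t)$, consisting of a complex function and its momentum, with Sobolev norms $\|u\|_s$ defined in Section 2. The state $u=0$ is AdS. Our quantitative result is

\proclaim{Theorem 1.2} There is a state $u_*$ in the lowest normal mode with the following property. Let $s,N,\gamma>0$. For every sufficiently small $\epsilon$ there is a smooth vacuum solution on an interval $[0,t_\epsilon]$, $t_\epsilon\le\epsilon^{-2-\gamma}$, such that $u(0)$ is a finite sum of normal modes and
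$$
\|u(0)-\epsilon u_*\|_s=o(\epsilon),\qquad R_{abcd}R^{abcd}\big|_{t=t_\epsilon,\,x=0}\ge\epsilon^{-N}. \tag 1.2
$$
\endproclaim

We do not follow the solutions beyond $t_\epsilon$. Whether data that are small in $C^\infty$ can form a trapped surface remains open, and so does the case of dimension $3+1$.

The mechanism is the following. Radial light rays bounce between the center and infinity with period close to $\pi$, and they are parametrized by a circle. We add to the lowest mode, of amplitude $\epsilon$, the next mode with amplitude $\epsilon\eta$, where $\eta$ is a small power of $\epsilon$. For one particular elliptic polarization of the lowest mode, the beat of the two modes travels around the circle at the mean speed of the rays. In a rotating frame the return map of the rays is then close to
$$
\theta\mapsto\theta-\frac{\pi\kappa}2\sin2\theta,\qquad \kappa\approx\epsilon^2\eta. \tag 1.3
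$$
A short wave packet on the attracting ray $\theta=0$ is blue-shifted by the factor $e^{\kappa t}$. The background itself is protected by the dispersion of the intermediate modes, and persists for a time much longer than $\kappa^{-1}\log(1/\epsilon)$. So the blue-shift exceeds every power of $1/\epsilon$, and a packet which is initially negligible in any given norm ends up with large curvature.

Growth along an attracting ray is known for a string with a moving end [Co] and for internal waves [CS]. The idea of letting a few low modes generate the transport which drives a cascade appears in the work of Maspero and Murgante [MM] on a quasilinear Schr\"odinger equation. Lemma 3.1 below is a vacuum analogue of the selection rule found in [CEV] for a scalar field.

\head 2. Asymptotically AdS space-times with Bianchi IX symmetry \endhead

We first reduce the Einstein equations to a Hamiltonian system in one space dimension. We then compare this system with a transport equation on a circle.

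Let $\sigma_1,\sigma_2,\sigma_3$ be the left invariant forms of $S^3$, with $d\sigma_0=\frac14\sum\sigma_j^2$. For a complex function $\phi(t,x)$ put $B_j=-2\,\text{Re}(e^{2\pi ij/3}\phi)$ and
$$
g=\frac1{\cos^2x}\Big(-Ae^{-2\delta}dt^2+\frac{dx^2}A+\frac{\sin^2x}4\sum_je^{2B_j}\sigma_j^2\Big). \tag 2.1
$$
This ansatz is due to Bizo\'n, Chmaj and Schmidt [BCS]; see [DH2] for the triaxial case, and [BR2] for (2.1) with $\phi$ real. The metric $\frac14\sum e^{2B_j}\sigma_j^2$ has scalar curvature $6(1-W)$, where
$$
W=1-\frac13\sum_j(2e^{-2B_j}-e^{4B_j})=8|\phi|^2-\frac{80}3\text{Re}\,\phi^3+56|\phi|^4+\cdots. \tag 2.2
$$
We use the notation
$$
z=\sin^2x,\quad\zeta=\cos^2x,\quad\rho=\sin x\cos x,\quad dv=\tan^3x\,dx=\frac{z\,dz}{2\zeta^2},\quad c=Ae^{-\delta},
$$
and a prime means $d/dz$. The equations $Ric=-4g$ become
$$
\phi_t=cP,\qquad P_t=\cot^3x\,(\tan^3x\,c\,\phi_x)_x-e^{-\delta}\frac{\nabla W}{2z}, \tag 2.3
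$$
where $\nabla W$ is the real gradient in $\phi$ and, with $G=|P|^2+|\phi_x|^2$,
$$
\delta=\int_z^1G\,dz,\qquad\mu:=e^{-\delta}-c=\frac{2\zeta^2}z\int_0^ze^{-\delta}\Big(G+\frac Wz\Big)dv. \tag 2.4
$$
These are the $tt$, $xx$ and trace-free angular equations. The others follow from the symmetry, the Bianchi identities and regularity at the center. Differentiating (2.4) gives
$$
\aligned
\mu_x&=-(4\tan x+2\cot x)\mu+2\rho e^{-\delta}(G+W/z),\\
c_x&=(4\tan x+2\cot x)\mu-2e^{-\delta}W\cot x.
\endaligned \tag 2.5
$$
The system for $u=(\phi,P)$ is Hamiltonian with respect to the real inner product of $L^2(dv)$, with
$$
H=\frac12\int e^{-\delta}\Big(G+\frac Wz\Big)dv. \tag 2.6
$$

We call a state smooth if $\phi=z\zeta^2f$ and $P=z\zeta^2p$, with $f,p$ smooth functions of $z\in[0,1]$. Then $A$ and $\delta$ are smooth in $z$, and $A-1=O(z^2\zeta^2)$, $\delta=O(\zeta^4)$. So a smooth solution with $c>0$ defines a smooth asymptotically AdS vacuum space-time.

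\proclaim{Lemma 2.1} At the center, $R_{abcd}R^{abcd}=40+3456\,|f(t,0)|^2$.
\endproclaim
\demo{Proof} Use Cartesian coordinates $y$ with $r=|y|=\tan x$. Then $r^2\sigma_j/2=\langle J_jy,dy\rangle$ for a quaternionic triple $J_j$. Write $B_j=\beta_j(t)r^2+O(r^4)$. After a change of the time variable, $g=g_{AdS}+2\sum\beta_j\langle J_jy,dy\rangle^2+O(r^4)$. So the curvature at $y=0$ differs from that of AdS by the trace-free tensor $-6\sum\beta_jJ_j\otimes J_j$. Its squared norm is $576\sum\beta_j^2=3456|f|^2$.
\enddemo

Let $\Delta=\cot^3x\,\partial_x\tan^3x\,\partial_x$ and $L=-\Delta+8/z$. Then
$$
L(z\zeta^{2+n})=(2n+6)^2z\zeta^{2+n}-4n(n+2)z\zeta^{1+n}. \tag 2.7
$$
The orthonormal eigenfunctions of $L$ are $e_k=z\zeta^2f_k$, $k\ge0$, where $f_k$ is the Jacobi polynomial of degree $k$ for the weight $z^3\zeta^2/2$. The eigenvalues are $\omega_k^2$ with $\omega_k=2k+6$. We call $k$ the level and $\omega_k$ the frequency. We choose $f_k(0)>0$. The standard formulas for Jacobi polynomials give $f_k(0)\approx\omega_k^{7/2}$ and
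$$
\cos2x\,e_k=\gamma_{k+1}e_{k+1}-\frac5{\omega_k^2-1}e_k+\gamma_ke_{k-1},\qquad\gamma_k=\frac{\sqrt{k(k+5)}}{2k+5}. \tag 2.8
$$
For $\phi=\sum\phi_ke_k$ and $P=\sum P_ke_k$ put
$$
\|u\|_s^2=\sum_k\omega_k^{2s}|\phi_k|^2+\omega_k^{2s-2}|P_k|^2.
$$
Let $\Cal P_Q$ be the space of states of level at most $Q$.

Acting on $f$, the operator $36-L$ is the Laplacian of $S^{13}\subset R^8\times R^6$ on $SO(8)\times SO(6)$ invariant functions. So $\|u\|_s$ is equivalent to the norm of $(f,p)$ in $H^s\times H^{s-1}(S^{13})$, and these norms together define the $C^\infty$ topology on $f,p$. Put $[u]=|P|+|\phi_x|+|\phi|/\rho$. The Hardy-Rellich inequalities, of order at most $3$ in $R^8$ and at most $2$ in $R^6$, and the one-dimensional Sobolev inequality give
$$
\|[u]\|_{L^2(dv)}\approx\|u\|_1,\qquad\|[u]/\rho\|_{L^2(dv)}\lesssim\|u\|_2,\qquad[u]\lesssim\zeta\|u\|_3. \tag 2.9
$$

We write (2.3) as $u_t=\Cal V(u)=\Cal A(c(u))u+(0,S(u))$, where
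$$
\Cal A(\beta)(\phi,P)=(\beta P,\,-\beta L\phi+\beta_x\phi_x),\qquad S=-\frac1z\Big(e^{-\delta}\big(\tfrac12\nabla W-8\phi\big)+8\mu\phi\Big).
$$
Thus $D\Cal V(u)h=\Cal A(c(u))h+K(u)h$, with $K(u)h=\Cal A(Dc(u)h)u+(0,DS(u)h)$.

\proclaim{Lemma 2.2} For $\|u\|_3\le1$ we have
$$
\|c(u)\|_{W^{2,\infty}}\lesssim1,\qquad\|Dc(u)h\|_{L^\infty}\lesssim\|h\|_2,\qquad\|K(u)h\|_1\lesssim\|h\|_1,
$$
where $c$ is regarded as an even $\pi$-periodic function of $x$. If also $u\in\Cal P_Q$, then $\|K(u)h\|_2\le C_Q\|h\|_1$.
\endproclaim
\demo{Proof} By (2.4) and (2.9), $|\mu|\lesssim z\zeta^2$. Then (2.5) gives $|c_x|\lesssim\rho$ and $|c_{xx}|\lesssim1$. Let $\beta$ be any of $D\delta(u)h$, $D\mu(u)h$, $Dc(u)h$, and let $\ell=\zeta^2\log(4/x)$. The Cauchy-Schwarz inequality in (2.4), followed by (2.5), gives $|\beta|\lesssim\|h\|_2$ and
$$
|\beta|\lesssim\ell\|h\|_1,\qquad|\beta_x|\lesssim\frac\ell\rho\|h\|_1+\rho[h],\qquad|(Dc(u)h)_{xx}|\lesssim\frac\ell{\rho^2}\|h\|_1+[h].
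$$
Note that $\ell/\rho\in L^2(dv)$ and $\ell\lesssim1/\rho$. Since $[u]\lesssim\zeta$, the functions $DS(u)h$ and $\beta_x[u]$ are $O(\|h\|_1)$ in $L^2(dv)$. So is $\beta(|P_x|+|P|/\rho+|L\phi|)$, by the second inequality of (2.9) for the state $(P,L\phi)$. This proves the third estimate. If $u\in\Cal P_Q$, then $\phi$, $P$, $L\phi$ and $LP$ are $z\zeta^2$ times polynomials. The factor $z\zeta^2$ absorbs the additional power of $1/\rho$ which comes from one more derivative, and the last estimate follows from the same bounds.
\enddemo

These bounds remain true when the real and imaginary parts of $u$ are complexified. By Cauchy's estimates, the Taylor terms of order $r$ in $u$ satisfy them with an extra factor $2^{-r}$ on a smaller ball, and are Lipschitz in $\|u\|_3$ with constants of the same size. The Taylor terms map polynomials in $z$ to polynomials. Each integration in (2.4) raises the degree by one and involves at least two factors. So a term of $\Cal V$ with inputs of levels $k_1,\dots,k_r$ has outputs only at levels $k$ with
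$$
k+4\le\sum_i(k_i+4). \tag 2.10
$$
We combine this with a standard fact: if $h_j$ has frequencies at most $R2^j$, then
$$
\Big\|\sum h_j\Big\|_{s+s'}^2\lesssim R^{2s'}\sum2^{2js'}\|h_j\|_s^2,\qquad s'>0. \tag 2.11
$$

Now define a function on the circle $R/\pi Z$ by
$$
\Cal Fu(\theta)=\sum_k\phi_k\cos\omega_k\theta-\omega_k^{-1}P_k\sin\omega_k\theta. \tag 2.12
$$
Its $H^s$ norm, also written $\|\cdot\|_s$, is equivalent to $\|u\|_s$. The linear flow of AdS becomes $F_t=-F_\theta$.

\proclaim{Lemma 2.3} For an even $\pi$-periodic $\beta$ put $\Cal R(\beta)=\Cal F\Cal A(\beta)+\beta\,\partial_\theta\Cal F$. If $h$ has frequencies in $[\Lambda,4\Lambda]$, then
$$
\|\Cal R(\cos2nx)h\|_1\lesssim n^2\Lambda^{-1}(1+n/\Lambda)^2\|h\|_1.
$$
\endproclaim
\demo{Proof} Let $\Cal Ce_k=\cos\omega_k\theta$, $\beta=\cos2nx$ and $E_n=\Cal C\beta-\beta\Cal C$. By (2.8), $E_1$ has $L^2$ norm $O(\Lambda^{-2})$ on frequencies at least $\Lambda/2$. The Chebyshev recurrence gives
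$$
E_n=U_{n-1}E_1+2\sum_{0<i<n}U_{n-1-i}E_1\cos2ix,
$$
where $U_i=\sin(2(i+1)\theta)/\sin2\theta$ is bounded by $i+1$. So $E_n$ has norm $O(n^2\Lambda^{-2})$ on frequencies at least $\Lambda$; for $n>\Lambda/4$ this is trivial. Since $-\beta L\phi+\beta_x\phi_x=-\frac12(\beta L+L\beta+(\Delta\beta))\phi$, the even part of $\Cal R(\beta)(\phi,P)$ is $E_nP$, and the derivative of its odd part is
$$
\tfrac12\big(E_nL\phi-\partial_\theta^2E_n\phi+\Cal C((\Delta\beta)\phi)-\beta_{\theta\theta}\,\Cal C\phi\big).
$$
As $|\Delta\beta|+|\beta_{\theta\theta}|\lesssim n^2$, the estimate follows.
\enddemo

Let $S_j$ be smooth cutoffs to frequencies at most $2^{j+1}$, let $\Delta_j=S_j-S_{j-1}$, and let $T_\beta F=\sum_jS_{j-3}\beta\,\Delta_jF$ be the paraproduct. We recall from the paradifferential calculus [Me] that, for real $\beta$ and any differential operator $\Cal D$ of order $s$ with smooth coefficients,
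$$
\|T_\beta F\|_s\lesssim\|\beta\|_{L^\infty}\|F\|_s,\qquad|\text{Re}\langle\Cal DT_\beta F_\theta,\Cal DF\rangle|\lesssim\|\beta\|_{W^{1,\infty}}\|F\|_s^2. \tag 2.13
$$

\proclaim{Proposition 2.4} Let $\bar u\in\Cal P_Q$, let $w$ be smooth, and let $\|\bar u\|_3+\|w\|_3$ be small. Put $F=\Cal Fw$ and $\tilde c=c(\bar u+w)-c(\bar u)$. Then
$$
\Cal F\big(\Cal V(\bar u+w)-\Cal V(\bar u)\big)=-c(\bar u)F_\theta+\Cal B(\bar u)F-T_{\tilde c}F_\theta+R, \tag 2.14
$$
where the first two terms are $\Cal FD\Cal V(\bar u)w$. The operator $\Cal B(\bar u):H^s\to H^{s+1}$, $s\ge1$, is analytic in $\bar u$ and vanishes at $\bar u=0$. Moreover, for $s>1$,
$$
\|R\|_s\lesssim\|w\|_3\|w\|_s,\qquad\|\tilde c\|_{L^\infty}\lesssim\|w\|_2,\qquad\|\tilde c\|_{W^{2,\infty}}\lesssim\|w\|_3. \tag 2.15
$$
\endproclaim
\demo{Proof} We have $\Cal B\Cal F=\Cal R(c(\bar u)-1)+\Cal FK(\bar u)$, and we extend $\Cal B$ by zero to the frequencies $0,\pm2,\pm4$. Its properties follow from Lemmas 2.2 and 2.3, (2.10) and (2.11). The bounds on $\tilde c$ follow from Lemma 2.2.

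With $u_j=\bar u+S_{j-1}w+t\Delta_jw$, telescoping shows that the part of $\Cal V(\bar u+w)-\Cal V(\bar u)$ which is not linear in $w$ is
$$
\sum_j\int_0^1\big(\Cal A(c(u_j)-c(\bar u))+K(u_j)-K(\bar u)\big)\Delta_jw\,dt.
$$
The function $\beta_j=c(u_j)-c(\bar u)-S_{j-3}\tilde c$ satisfies $2^j|\beta_j|+|\partial_x\beta_j|\lesssim\|w\|_3$, because $\|u_j-\bar u-w\|_2\lesssim2^{-j}\|w\|_3$. Therefore
$$
\Cal A(\beta_j)\Delta_jw,\qquad(K(u_j)-K(\bar u))\Delta_jw,\qquad\Cal R(S_{j-3}\tilde c)\Delta_jw
$$
are all $O(\|w\|_3\|\Delta_jw\|_1)$ in the norm $\|\cdot\|_1$. For the last one we use Lemma 2.3 and the bound $\sum_{n\le2^j}n^2|\tilde c_n|\lesssim2^{j/2}\|\tilde c_{xx}\|_{L^2}$ on the Fourier coefficients. These three terms make up $R$. Their Taylor terms of order $r$ decay geometrically in $r$ and have frequencies $O(r2^j)$. So (2.11) gives the bound on $R$.
\enddemo

With $\bar u=0$, (2.13)--(2.15) give $\frac d{dt}\|u\|_s\lesssim\|u\|_3\|u\|_s$ for integers $s\ge2$, for solutions and for their Galerkin approximations. The difference of two solutions is controlled in $\|\cdot\|_1$ by Lemma 2.2. Hence a smooth state with small $\|u\|_3$ is the initial value of a unique smooth solution, and this solution continues as long as $\|u\|_3$ stays small.

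\head 3. The resonant system \endhead

Our goal here is to find the polarization for which the beat of the two lowest modes keeps pace with the light rays. Introduce amplitudes $a_{k\pm}$ for the two circular polarizations by
$$
\phi=\sum\omega_k^{-1/2}(a_{k+}+\bar a_{k-})e_k,\qquad P=-i\sum\omega_k^{1/2}(a_{k+}-\bar a_{k-})e_k.
$$
Then $i\dot a=\partial H/\partial\bar a$, and the linear flow $a_{k\pm}\mapsto e^{-i\omega_kt}a_{k\pm}$ has period $\pi$.

Consider two terms $ee^{-i\omega t}$ and $\tilde ee^{-i\tilde\omega t}$ of a linear solution $\phi$, where $e,\tilde e$ are real eigenfunctions and $\omega,\tilde\omega$ may have either sign. To this pair we attach
$$
w=e\tilde e,\quad G=\omega\tilde\omega w+4z\zeta e'\tilde e',\quad m=2\int_0^z\Big(G+\frac{8w}z\Big)dv,\quad\psi=\int_z^1G\,dz+\frac{\zeta^2m}z.
$$
They are the coefficients of $e^{-i(\omega-\tilde\omega)t}$ in the quadratic parts of $|\phi|^2$, $G$, $z\mu/\zeta^2$ and $1-c$. Differentiation and the eigenvalue equations give
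$$
\psi'=\frac{8w}z-\frac{1-z^2}{z^2}m,\qquad m=\frac{4z^2}\zeta\,\frac{\omega e\tilde e'-\tilde\omega\tilde ee'}{\omega-\tilde\omega}\quad(\omega\ne\tilde\omega). \tag 3.1
$$
For two pairs, an integration by parts gives
$$
\Gamma(1,2):=\int_0^1(m_1G_2+m_2G_1)\,dz=-\int_0^1\Big(\psi_1'm_2+\frac{8m_1w_2}z\Big)dz. \tag 3.2
$$

The cubic part of $H$ is $-\frac{40}3\int z^{-1}\text{Re}\,\phi^3dv$. The polynomial $e_k$ has degree $\omega_k/2$, so $e_ie_j/z$ is orthogonal to $e_l$ when $\omega_l\ge\omega_i+\omega_j$. Thus the cubic part has zero average along the linear flow. By the usual normal form, the Taylor expansion of the time $\pi$ map is $a+\pi X(a)+O(a^4)$, where $X=-i\partial\bar H/\partial\bar a$ and $\bar H$ is the average along the linear flow of
$$
28\int\frac{|\phi|^4}z\,dv-800\Big\langle\frac{\phi^2}z,(\partial_t^2+L)^{-1}\frac{\phi^2}z\Big\rangle-\frac14\int mG\,dz. \tag 3.3
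$$
Here $m$ stands for the whole quadratic part of $z\mu/\zeta^2$.

\proclaim{Lemma 3.1} a) $\bar H$ contains only monomials of the type $aa\bar a\bar a$. Its flow conserves $I_\pm=\sum_k|a_{k\pm}|^2$ and $\sum_kk|a_k|^2$.

b) If $\omega>0>\tilde\omega$, the Fourier series of $\psi$ in $x$ has no term $\cos(\omega-\tilde\omega)x$.
\endproclaim
\demo{Proof} Let $E_d$ be the monic multiple of $e_{d-3}$. Then
$$
E_d=z^d-\frac{d^2+d-2}{2d-1}z^{d-1}+\cdots.
$$
Let pair $1$ consist of $E_i,E_j$ with frequencies $2i,-2j$. Put $D=i+j$ and $n=2ij/D$. From (3.1),
$$
m_1=-4nz^D+\cdots,\qquad\psi_1'=-4n\big(z^D-\tfrac D2z^{D-1}+\cdots\big).
$$
So $\psi_1$ is a multiple of $(z-\frac12)^{D+1}$ plus a polynomial of degree at most $D-1$. Since $z-\frac12=-\frac12\cos2x$, this proves b).

For a) we must exclude the resonances $l=i+j+d$ among $E_i,E_j,E_d,E_l$. The first two terms of (3.3) do not contribute, because they pair $E_l$ with polynomials of lower degree. The third contributes terms $\Gamma(1,2)$, where pair $2$ consists of $E_l,E_d$ with frequencies $2l,2d$. Put $Y=-4z^2\psi_1'/\zeta=-16n(z^{D+1}+(1-\frac D2)z^D+\cdots)$. By (3.1) and (3.2), $D\,\Gamma(1,2)=\int E_lR\,dz$, where
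$$
\aligned R&=lYE_d'+d(YE_d)'-8Dm_1E_d/z\\&=-16nd\big((2l+1)z^l-(l-2)(l+1)z^{l-1}+\cdots\big).\endaligned
$$
The polynomial $R$ is divisible by $z^2$, and its two leading terms are those of a multiple of $zE_{l+1}/\zeta^2$. So $\zeta^2R/z$ is a combination of $E_{l+1}$ and the $E_k$ with $k<l$. Hence $\Gamma(1,2)=0$. Finally, (3.3) is invariant under $\phi\mapsto e^{i\vartheta}\phi$, so $I_+-I_-$ is conserved as well as $I_++I_-$.
\enddemo

The monomials of $\bar H$ with at most two factors of positive level are
$$
\aligned&\frac{p_0}2(|a_{0+}|^4+|a_{0-}|^4)+q_0|a_{0+}a_{0-}|^2\\
&+\sum_{k\ge1,\,\pm}\big(p_k|a_{0\pm}a_{k\pm}|^2+q_k|a_{0\mp}a_{k\pm}|^2+r_ka_{0\pm}\bar a_{0\mp}\bar a_{k\pm}a_{k\mp}\big).\endaligned \tag 3.4
$$
Write $\omega=\omega_k$ and $\langle F\rangle_k=\int Fe_k^2\,dv$. Expanding (3.3), we obtain
$$
\aligned
6\omega p_k&=112V_k-3200J_k^+-\tfrac14(\Gamma_k+\Gamma_k^-)\qquad(k\ge1),\\
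6\omega q_k&=112V_k-3200J_k^--\tfrac14(\Gamma_k+\Gamma_k^+)\qquad(k\ge0),\\
6\omega r_k&=112V_k-3200J_k^0-\tfrac14(\Gamma_k^-+\Gamma_k^+)\qquad(k\ge1),\\
36p_0&=56V_0-1600J_0^+-\tfrac14\Gamma_0.
\endaligned \tag 3.5
$$
Here, since $e_0=\sqrt{120}\,z\zeta^2$,
$$
\gathered V_k=120\langle z\zeta^4\rangle_k,\qquad J_k^\pm=120\big\langle\zeta^2e_k,(L-(\omega\pm6)^2)^{-1}\zeta^2e_k\big\rangle,\\
J_k^0=\langle e_k^2/z,L^{-1}(e_0^2/z)\rangle=\tfrac15\langle\zeta^2+3\zeta^3+6\zeta^4\rangle_k.\endgathered
$$
The number $\Gamma_k$ is (3.2) for the pairs $(e_0,e_0)$ and $(e_k,e_k)$, each with equal frequencies. The first of these pairs has
$$
m_0=48z^3(10-5z-2z^2),\qquad\psi_0=48(3\zeta^2+3\zeta^3-7\zeta^4-\zeta^5+3\zeta^6). \tag 3.6
$$
Using the equation of $e_k$ we get
$$
\aligned\Gamma_k&=\langle4\omega^2\psi_0+\Delta\psi_0-16\zeta^2m_0/z^2\rangle_k\\
&=\langle4\omega^2\psi_0+192(-15\zeta^2-107\zeta^3+141\zeta^4+89\zeta^5-108\zeta^6)\rangle_k.\endaligned
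$$
Lastly, $\Gamma_k^\pm$ is (3.2) for two copies of the pair $(e_0,e_k)$ with frequencies $6,\mp\omega$. By (3.1),
$$
\Gamma_k^\pm=1920\int_0^1z^4\zeta^5n\big((1+z)n-4\zeta f_k\big)dz,\qquad n=(1-3z)f_k\pm\frac6{\omega\pm6}z\zeta f_k'.
$$
All these numbers are rational. They are evaluated from (2.7), the formula $\int_0^1z^i\zeta^jdz=i!j!/(i+j+1)!$, and
$$
f_0=\sqrt{120},\qquad f_1=\sqrt{80}\,(4-7z),\qquad f_2=\sqrt{280}\,(5-20z+18z^2).
$$
The values, with the last three columns rounded, are
$$
\matrix
k&V_k&J_k^+&J_k^-&J_k^0&\Gamma_k&\Gamma_k^-&\Gamma_k^+\\
0&\frac{240}{77}&-\frac1{11}&\frac15&&2789.40&&193.09\\
1&\frac{13040}{3003}&-\frac{62}{429}&\frac{10}{33}&\frac{58}{165}&6248.17&3014.37&231.87\\
2&\frac{1840}{429}&-\frac{67}{429}&\frac{125}{429}&\frac{929}{2145}&10359.35&1429.18&214.21
\endmatrix
$$
Hence, within $10^{-3}$,
$$
\matrix
p_0=-10.482,&q_0=-28.793,&\\
p_1=-28.476,&q_1=-43.820,&r_1=-30.210,\\
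p_2=-32.783,&q_2=-51.590,&r_2=-21.940.
\endmatrix \tag 3.7
$$
A lowest mode with $I_++I_-=\epsilon^2$ changes the mean speed of radial light rays by $\nu\epsilon^2$ to leading order. By (3.6),
$$
\nu=-\frac1{6\pi}\int_0^\pi\psi_0\,dx=-\frac{593}{128}. \tag 3.8
$$

Where $a_{0\pm}\ne0$ we use the canonical coordinates $I_\pm$, $\vartheta_\pm=\arg a_{0\pm}$, and $b_{k\pm}=e^{-i\vartheta_\pm}a_{k\pm}$ for $k\ge1$. By Lemma 3.1, $\bar H$ is independent of $\vartheta$ and invariant under $b_k\mapsto e^{ik\theta}b_k$. When $I_++I_-=1$, its quadratic part in $b$ is $\sum\bar b_k\cdot(M_k+2k\nu)b_k$, where
$$
M_k=\pmatrix\hat p_kI_++\hat q_kI_-&r_k\sqrt{I_+I_-}\\ r_k\sqrt{I_+I_-}&\hat p_kI_-+\hat q_kI_+\endpmatrix,\qquad
\aligned\hat p_k&=p_k-p_0-2k\nu,\\ \hat q_k&=q_k-q_0-2k\nu.\endaligned
$$
A null vector of $M_k$ is a mode whose beat with the lowest mode moves with the rays.

\proclaim{Proposition 3.2} There are $I^*_\pm>0$ with $I_+^*+I_-^*=1$ such that, at $I=I^*$,

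a) $M_1$ has a null vector $\xi$ with $\sqrt{I_+}\,\xi_++\sqrt{I_-}\,\xi_-\ne0$;

b) $M_2$ is invertible;

c) for some $k_0$ and all $k\ge k_0$, the matrices $M_k$ and $M_{k+1}$ have no common eigenvalue.
\endproclaim
\demo{Proof} The trace of $M_k$ is $\hat p_k+\hat q_k$, and its determinant is $\hat p_k\hat q_k+((\hat p_k-\hat q_k)^2-r_k^2)I_+I_-$. By (3.7),
$$
\hat p_1=-8.728,\quad\hat q_1=-5.762,\quad\hat p_2=-3.770,\quad\hat q_2=-4.267.
$$
So $\det M_1=50.29-903.8\,I_+I_-$ is positive at $I_+=1$ and negative at $I_+=\frac12$. Let $I_+^*\approx0.941$ be its zero. For the null vector $\xi=(r_1\sqrt{I_+I_-},-(M_1)_{++})$, the sum in a) is $\sqrt{I_-}\,(r_1I_+-(M_1)_{++})$, and the last factor is about $-19.9$. The eigenvalues of $M_1$ are $0$ and about $-14.5$. Those of $M_2$ are about $1.2$ and $-9.2$. This proves a) and b).

For c), we claim that $p_k,q_k,r_k$ are given for all $k\ge1$ by rational functions of $k$. The operator $z$ is tridiagonal by (2.8). So is $z\zeta\,d/dz$ acting on the $f_k$, since it can be expressed through $z$ and $[L,z]$. Thus each quantity in (3.5) is a finite sum over closed paths in the integers starting at $k$, in which each $\gamma_j$ occurs to an even power. The entries $\gamma_j^2$ and $5/(\omega_j^2-1)$ are rational in $j$ and have no integer poles. Paths through negative levels contribute zero, because $\gamma_0=0$. The remaining denominators are $\omega$, $\omega\pm6$ and $(\omega+2j)^2-(\omega\pm6)^2$ with $|j|\le2$, and they do not vanish for $k\ge1$. This proves the claim.

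It follows that the resultant of the characteristic polynomials of $M_k$ and $M_{k+1}$ is a rational function of $k$. It is not zero at $k=1$, so it has finitely many zeros.
\enddemo

\head 4. Space-times with an attracting light ray \endhead

We now build the background. We may assume $\gamma\le\frac1{10}$, and we put
$$
\eta=\epsilon^{\gamma/2},\qquad T=\epsilon^{-2}\eta^{-5/4},\qquad\tau=\epsilon^2t.
$$
Thus $\epsilon\le\eta^{20}$ and $T\le\epsilon^{-2-\gamma}$. From now on implicit constants may depend on everything except $\epsilon$ and $t$. Let $u_*$ be the state with $a_{0\pm}=\sqrt{I_\pm^*}$ and all other amplitudes zero. A phase factor in $\xi$ will be fixed below.

\proclaim{Proposition 4.1} There is a constant $\kappa_0>0$ with the following property. For every $N\ge3$ there is $Q$ such that, for small $\epsilon$, there is a curve $\bar u:[0,T]\to\Cal P_Q$ satisfying

a) $\bar u(0)=\epsilon u_*+O(\epsilon\eta)$, $\bar u=O(\epsilon)$, and $\|\bar u_t-\Cal V(\bar u)\|_5\lesssim\epsilon^N$;

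b) at the times $t=n\pi$, the state $\epsilon^{-1}\bar u$ has coordinates
$$
I=I^*+O(\epsilon^{1/2}),\qquad b_1=\eta e^{-2i\nu\tau}\xi+O(\eta^{3/2}),\qquad b_k=O(\eta^{3/2})\quad(k\ge2);
$$

c) the flow of $\dot\theta=c(\bar u)(t,\theta)$ on $R/\pi Z$, from time $n\pi$ to time $(n+1)\pi$, is
$$
\Theta_n(\theta)=\theta+\pi\nu\epsilon^2-\frac{\pi\kappa}2\sin2(\theta-n\pi\nu\epsilon^2)+O(\kappa\eta^{1/2}) \tag 4.1
$$
in every $C^k$ norm, where $\kappa=\kappa_0\epsilon^2\eta$.
\endproclaim
\demo{Proof} We let $\bar u$ solve the Hamiltonian system of $H$ restricted to $\Cal P_Q$. Conservation of $H$ gives $\bar u=O(\epsilon)$. The resonant Hamiltonian of this system is (3.3) with a projection inserted in the second term. Lemma 3.1 holds for it with the same proof, and the matrices $M_k$ are unchanged for $k\le Q-2$. The main task is to show that the high levels stay almost empty.

For $0<\varrho<1$ put $|a|_\varrho=\sum\varrho^{-k-4}|a_k|$. By (2.10), the Taylor term of order $r$ of the vector field is bounded by $C^r|a|_\varrho^r$ in this norm, uniformly in $\varrho$. Hence the Taylor expansion of the period map is valid in this norm as long as $|a|_\varrho$ is small. Under the same condition, (2.10) shows that the part of $\Cal V(\bar u)$ above level $Q$ is $O(\varrho^Q)$ in $\|\cdot\|_5$.

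Let $\Cal W$ be multiplication of level $k$ by $\varrho^{-\min(\max(k,k_0),Q-2)}$. The Euclidean norm $|\Cal Wb|$ and the norm $|b|_\varrho$ agree up to constants and a factor $\varrho^{-k_0-6}$. The estimates below lose finitely many factors $\varrho^{-C}$, with exponents $C$ depending on $k_0$ but not on $Q$. We take for $\varrho$ a positive power of $\eta$, independent of $Q$, such that all these losses are at most $\eta^{-1/10}$. Then we choose $Q$ with $\varrho^Q\le\epsilon^N$.

Interpolate the states $\epsilon^{-1}\bar u(n\pi)$ linearly in $\tau$, and replace $b_k$ by $e^{2ik\nu\tau}b_k$. Suppose that, up to some $\tau\le\eta^{-5/4}$, we have $|I-I^*|\le\epsilon^{1/2}$ and $|b|_\varrho\le\eta\varrho^{-C}$. The interpolated curve then solves the resonant system with an error $O(\epsilon\varrho^{-C})$. This improves the bound on $I$, and gives
$$
i\frac{db}{d\tau}=Mb+\Cal Q(b)+O(\eta^3\varrho^{-C}).
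$$
Here $M=\bigoplus M_k$ at $I=I^*$, and $\Cal Q$ comes from the part of the Hamiltonian which is cubic in $b$. That part consists of monomials $b_jb_k\bar b_{j+k}$ with $j,k\ge1$ and their conjugates. Regard $\xi$ as a vector of level $1$. Then $\Cal Q(\xi)$ has level $2$. Since $j+k=1$ is impossible, $M'=D\Cal Q(\xi)$ is complex linear and Hermitian, and it couples only adjacent levels. The unknown $y=b-\eta\xi+\eta^2M_2^{-1}\Cal Q(\xi)$ satisfies
$$
i\frac{dy}{d\tau}=(M+\eta M')y+O(\eta^3\varrho^{-C})
$$
in the weighted norm, as long as $|\Cal Wy|\le\eta^{3/2}$. We take the initial values $I=I^*$, $\vartheta=0$, $y=0$.

The matrix $\Cal WM'\Cal W^{-1}-M'$ has norm $O(\varrho^{-1})$, and it couples only levels $k,k+1$ with $k_0\le k\le Q-3$. By Proposition 3.2 c) it equals $[M,\Cal G]$ for some $\Cal G=O(\varrho^{-1})$. Therefore $Y=(1+\eta\Cal G)\Cal Wy$ satisfies
$$
i\frac{dY}{d\tau}=(M+\eta M')Y+O(\eta^3\varrho^{-C})
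$$
in the Euclidean norm. As $M+\eta M'$ is Hermitian, $|Y|\lesssim\eta^{3-1/10-5/4}=o(\eta^{3/2})$. So the assumed bounds hold up to time $T$, and a) and b) follow.

For c), $\Theta_n(\theta)-\theta$ equals, up to $O(\epsilon^3)$, the integral of the quadratic part of $c-1$ along the ray $x=\theta+t$ over one period. Pairs of opposite polarizations contribute nothing, by Lemma 3.1 b). The remaining pairs of level $0$ give $\pi\nu\epsilon^2$, up to the error in (4.1). For the pair $(e_0,e_1)$ with frequencies $6,8$, (3.1) gives
$$
\psi'=\sqrt{9600}\cdot16z\zeta^3(1-7z+3z^2),\qquad\frac1\pi\int_0^\pi\psi\cos2x\,dx=\sqrt{9600}\cdot\frac{231}{1024}\ne0.
$$
So these pairs contribute a nonzero constant times
$$
\epsilon^2\eta\,\text{Re}\Big(\big(\sqrt{I_+^*}\,\xi_++\sqrt{I_-^*}\,\xi_-\big)e^{2i(\theta-\nu\tau)}\Big).
$$
By Proposition 3.2 a) we can choose the phase of $\xi$ so that this is the sine term of (4.1). All other contributions are $O(\epsilon^2\eta^{3/2})$.
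\enddemo

\head 5. Growth of the curvature \endhead

We first show that, up to a fixed power of $\epsilon$, no perturbation of $\bar u$ grows faster than a packet on the attracting ray. Write $\bar c=c(\bar u)$ and $\Cal B=\Cal B(\bar u)$.

\proclaim{Lemma 5.1} Let $s=2$ or $5$. Let $Z(t)$ be smooth, lie in the range of $\Cal F$, and satisfy on $[0,T']\subset[0,T]$
$$
Z_t=-\bar cZ_\theta+\Cal BZ-T_{\tilde c}Z_\theta+E,\qquad Z(0)=0,
$$
where $\tilde c$ is real, $\|\tilde c\|_{W^{1,\infty}}\le\epsilon^3$ and $\|E\|_s\le E_0e^{(s-1/2)\kappa t}$. Then
$$
\|Z(t)\|_s\lesssim\epsilon^{-4}E_0\,e^{(s-1/2)\kappa t}. \tag 5.1
$$
\endproclaim
\demo{Proof} Fix a period $[n\pi,(n+1)\pi]$. Put $Z_n=Z(n\pi)$, and let $e$ be the supremum of $\|E\|_s$ over this period. We pass to the frame moving with unit speed, which replaces $\bar c$ by $\bar c-1=O(\epsilon^2)$. Let $U$ denote the propagator of $Z_t=-(\bar c-1)Z_\theta$. It is bounded on each $H^r$, and $U-1=O(\epsilon^2)$ from $H^{r+1}$ to $H^r$. For $r\ge1$, as operators from $H^r$ to $H^{r+1}$,
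$$
\Cal B=O(\epsilon),\qquad\int_{n\pi}^{(n+1)\pi}\Cal B\,dt=O(\epsilon^2). \tag 5.2
$$
The second bound holds because the part of $\Cal B$ linear in $\bar u$ comes from the cubic part of $H$, whose average is zero.

We begin with an estimate suited to high frequencies. By (2.13), during the period $\|Z\|_r\lesssim\|Z_n\|_r+e$ for $r=s-1,s$. Therefore
$$
\|Z-Z_n\|_{s-1}\lesssim\epsilon^2\|Z_n\|_s+\epsilon\|Z_n\|_{s-1}+e.
$$
With $U=U((n+1)\pi,t)$, (2.13) also gives
$$
\frac d{dt}\|\partial_\theta^sUZ\|_0^2=2\text{Re}\langle\partial_\theta^sU\Cal BZ,\partial_\theta^sUZ\rangle+O(\epsilon^3\|Z\|_s^2+e\|Z\|_s).
$$
Since $\Cal B$ gains a derivative, we may replace the inner product by $\langle\partial_\theta^s\Cal BZ_n,\partial_\theta^sZ_n\rangle$, at the cost of
$$
O\big((\epsilon^3\|Z_n\|_s+\epsilon^2\|Z_n\|_{s-1}+e)(\|Z_n\|_s+e)\big).
$$
By (5.2), the time integral of the new inner product obeys the same bound. At the start of the period $UZ=Z_n\circ\Theta_n^{-1}$, and $d\Theta_n/d\theta\ge1-\pi\kappa-C\kappa\eta^{1/2}$. So
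$$
\|\partial_\theta^sZ_{n+1}\|_0\le\big(1+(s-\tfrac12)\pi\kappa+C\kappa\eta^{1/2}\big)\|\partial_\theta^sZ_n\|_0+C\epsilon^2\|Z_n\|_{s-1}+Ce. \tag 5.3
$$

Next we treat the low frequencies. Let $\Cal S$ be the propagator of the equation with $\tilde c=E=0$, and $\Cal S_n$ its value over the whole period. Then $Z_{n+1}-\Cal S_nZ_n=O(\epsilon^3\|Z_n\|_2+e)$ in $H^1$. Put $\Cal T=-(\bar c-1)\partial_\theta$. The operator $U-1-\int\Cal T$ with values in $H^{1/2}$ is $O(\epsilon^2)$ on $H^{3/2}$ and $O(\epsilon^4)$ on $H^{5/2}$, hence $O(\epsilon^3)$ on $H^2$. Applying Duhamel's formula twice, with time-ordered integrals, we get
$$
\Cal S_n=U+\int U\Cal BU+\iint U\Cal BU\Cal B\Cal S=1+\int(\Cal T+\Cal B)+\iint\Cal B\Cal B+O(\epsilon^3)
$$
from $H^2$ to $H^{1/2}$. Expand the right side in $\bar u(n\pi)=\epsilon\alpha_n$. Its terms of order at most two are the derivative of the expansion of the period map. Thus, identifying states with their images under $\Cal F$,
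$$
\Cal S_n=1+\pi\epsilon^2DX(\alpha_n)+O(\epsilon^3). \tag 5.4
$$
The same formula shows that $DX(\alpha_n)$ is bounded from $H^{3/2}$ to $H^{1/2}$.

Let $(\hat I,\hat\vartheta,\hat b)$ be the differential of the coordinates $(I,\vartheta,b)$ at $\alpha_n$, applied to $Z_n$. Put
$$
\Cal L_n=\eta^{-1}|\hat I|+|\hat b|+\eta|\hat\vartheta|,
$$
where $|\hat b|$ is the $\ell^2$ norm. Then $\eta\|Z_n\|_{1/2}\lesssim\Cal L_n\lesssim\eta^{-1}\|Z_n\|_{1/2}$. We have $\alpha_{n+1}=\alpha_n+\pi\epsilon^2X(\alpha_n)+O(\epsilon^3)$. So in these coordinates (5.4) is, with the same error, one Euler step of length $\pi\epsilon^2$ for the linearized resonant system. That system has the form
$$
\frac{d\hat I}{d\tau}=0,\qquad\frac{d\hat\vartheta}{d\tau}=O(|\hat I|+\eta|\hat b|),\qquad i\frac{d\hat b}{d\tau}=\Cal M\hat b+O(\eta^{3/2}|\hat b|+\eta|\hat I|),
$$
with $\Cal M=\partial_b\partial_{\bar b}\bar H$ Hermitian. Indeed, the antilinear part $\partial_{\bar b}^2\bar H$ is a finite matrix, by the conservation of levels. Each of its terms contains two factors $b$, or one factor $b_k$ with $k\ge2$. So it is $O(\eta^{3/2})$ by Proposition 4.1 b). Moreover $|\Cal M\hat b|\lesssim|\hat b|^{1/3}\|Z_n\|_2^{2/3}$ by interpolation, and hence
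$$
|(1-i\pi\epsilon^2\Cal M)\hat b|^2=|\hat b|^2+\pi^2\epsilon^4|\Cal M\hat b|^2\le(|\hat b|+C\epsilon^3\|Z_n\|_2)^2.
$$
Altogether
$$
\Cal L_{n+1}\le(1+C\kappa\eta^{1/2})\Cal L_n+C\eta^{-1}(\epsilon^3\|Z_n\|_2+e). \tag 5.5
$$

Finally put $\Cal E_n=\|\partial_\theta^sZ_n\|_0+\eta^{-2s}\Cal L_n$. Splitting at the frequency $\eta^{-2}$ gives
$$
\|Z_n\|_{s-1}\lesssim\eta^2\|Z_n\|_s+\eta^{3-2s}\|Z_n\|_{1/2}\lesssim\eta^2\Cal E_n.
$$
Since $\epsilon\le\eta^{20}$, (5.3) and (5.5) yield
$$
\Cal E_{n+1}\le\big(1+(s-\tfrac12)\pi\kappa+C\kappa\eta^{1/2}\big)\Cal E_n+C\epsilon^{-1}e.
$$
There are at most $\epsilon^{-3}$ periods, and $\kappa\eta^{1/2}T=\kappa_0\eta^{1/4}$ is bounded. This proves (5.1).
\enddemo

\demo{Proof of Theorem 1.2} Let $M>21$ be a large number, to be fixed at the end. Take $\bar u$ from Proposition 4.1 with the exponent $M+6$. Define a ray $\theta(t)$ and a width $\lambda(t)$ by
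$$
\dot\theta=\bar c(t,\theta),\quad\theta(0)=0,\qquad\dot\lambda=\bar c_\theta(t,\theta(t))\,\lambda,\quad\lambda(0)=\epsilon^6.
$$
By (4.1) and induction, $\theta(n\pi)=n\pi\nu\epsilon^2+O(\eta^{1/2})$ modulo $\pi$. So the derivative of $\Theta_n$ at $\theta(n\pi)$ is $1-\pi\kappa+O(\kappa\eta^{1/2})$, and
$$
\lambda(t)\approx\epsilon^6e^{-\kappa t},\qquad0\le t\le T.
$$

Fix a smooth, even, nonzero function $\chi\ge0$ supported in $1\le|\omega|\le2$. Define the packet
$$
F^0=\epsilon^M\lambda\sum_{\omega\in2Z}\chi(\lambda\omega)e^{i\omega(\theta-\theta(t))}.
$$
It lies in the range of $\Cal F$, and $\|F^0\|_r\approx\Cal N_r:=\epsilon^M\lambda^{1/2-r}$. By Poisson summation, $F^0$ is $\epsilon^M$ times the periodization of a fixed Schwartz function of $(\theta-\theta(t))/\lambda$. Taylor's formula for $\bar c$ at $\theta(t)$, and the fact that $\Cal B$ gains a derivative, give
$$
\|F^0_t+\bar cF^0_\theta-\Cal BF^0\|_r\lesssim\lambda\,\Cal N_r,\qquad r=2,5. \tag 5.6
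$$
Define $t_*$ by $e^{5\kappa t_*/2}=\epsilon^{21-M}$. Since $\kappa T=\kappa_0\eta^{-1/4}$ is much larger than $\log(1/\epsilon)$, we have $t_*<T$. On $[0,t_*]$ we have $\Cal N_3\lesssim\epsilon^6$.

Let $u=\bar u+w$ be the solution of (2.3), (2.4) with $\Cal Fw(0)=F^0(0)$, and put $Z=\Cal Fw-F^0$. Suppose that $\|Z\|_r\le\Cal N_r$ for $r=2,5$ on an interval $[0,T']\subset[0,t_*]$. By interpolation, $\|w\|_r\lesssim\Cal N_r$ for $2\le r\le5$. In particular $\|w\|_3\lesssim\epsilon^6$.

By Proposition 2.4, $Z$ satisfies the equation of Lemma 5.1. The source $E$ consists of four terms: the residual of $\bar u$, the residual (5.6), the remainder $R$, and $-T_{\tilde c}F^0_\theta$. For $r=2,5$ their $H^r$ norms are bounded by constants times
$$
\epsilon^{M+6},\qquad\lambda\,\Cal N_r,\qquad\Cal N_3\,\Cal N_r,\qquad\Cal N_2\,\Cal N_{r+1}=\Cal N_3\,\Cal N_r
$$
respectively. Thus $\|E\|_r\lesssim\epsilon^6\Cal N_r$. Since $\Cal N_r(t)\approx\Cal N_r(0)e^{(r-1/2)\kappa t}$, Lemma 5.1 gives
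$$
\|Z\|_r\lesssim\epsilon^2\Cal N_r,\qquad2\le r\le5. \tag 5.7
$$
This improves the assumption, and it keeps $\|u\|_3\lesssim\epsilon$. So $u$ exists and is smooth on $[0,t_*]$, and (5.7) holds there.

Choose $t_\epsilon\in[t_*-2\pi,t_*]$ with $\theta(t_\epsilon)=0$ modulo $\pi$, so that the packet is at the center. By (2.12), $f(t,0)=\sum\phi_kf_k(0)$, where the $\phi_k$ are the cosine coefficients of $\Cal Fu$ and $f_k(0)\approx\omega_k^{7/2}$. At time $t_\epsilon$ the cosine coefficients of $F^0$ are nonnegative, so $F^0$ contributes an amount comparable to $\epsilon^M\lambda^{-7/2}=\Cal N_4$. The contribution of $Z$ is
$$
O\big(\|Z\|_3^{1/2}\|Z\|_5^{1/2}\big)=O(\epsilon^2\Cal N_4),
$$
and that of $\bar u$ is $O(\epsilon)$. Hence
$$
|f(t_\epsilon,0)|\approx\Cal N_4(t_*)\approx\epsilon^{(42-2M)/5}.
$$
On the other hand, $\|u(0)-\epsilon u_*\|_s\lesssim\epsilon\eta+\epsilon^{M+3-6s}$. If $M$ is large in terms of $s$ and $N$, Lemma 2.1 now gives (1.2).
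\enddemo

\demo{Proof of Theorem 1.1} Apply Theorem 1.2 with $s=N=j$, and with $\epsilon=\epsilon_j\le1/j$ so small that $\|u(0)\|_j\le1/j$. Then $f$ and $p$ tend to zero in $C^\infty[0,1]$ at $t=0$. By (2.3) and (2.4), so do $f_t$, $p_t$, $\delta$, $(A-1)/z$, and the time derivatives of the last two. This gives a), and b) follows from (1.2).
\enddemo

\vskip 0.1in
\noindent{\bf References}:

\roster
\item"{[A]}" M. Anderson, On the uniqueness and global dynamics of AdS spacetimes, Class. Quantum Grav. 23 (2006), 6935-6953.

\item"{[BBGLL]}" V. Balasubramanian, A. Buchel, S. Green, L. Lehner and S. Liebling, Holographic thermalization, stability of anti-de Sitter space, and the Fermi-Pasta-Ulam paradox, Phys. Rev. Lett. 113 (2014), 071601.

\item"{[BCS]}" P. Bizo\'n, T. Chmaj and B. Schmidt, Critical behavior in vacuum gravitational collapse in $4+1$ dimensions, Phys. Rev. Lett. 95 (2005), 071102.

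\item"{[BGH]}" W. Boucher, G. Gibbons and G. Horowitz, Uniqueness theorem for anti-de Sitter spacetime, Phys. Rev. D 30 (1984), 2447-2451.

\item"{[BMR]}" P. Bizo\'n, M. Maliborski and A. Rostworowski, Resonant dynamics and the instability of anti-de Sitter spacetime, Phys. Rev. Lett. 115 (2015), 081103.

\item"{[BR1]}" P. Bizo\'n and A. Rostworowski, Weakly turbulent instability of anti-de Sitter spacetime, Phys. Rev. Lett. 107 (2011), 031102.

\item"{[BR2]}" P. Bizo\'n and A. Rostworowski, Gravitational turbulent instability of AdS$_5$, Acta Phys. Polon. B 48 (2017), 1375.

\item"{[CEV]}" B. Craps, O. Evnin and J. Vanhoof, Renormalization group, secular term resummation and AdS (in)stability, JHEP 10 (2014), 048.

\item"{[Co]}" J. Cooper, Asymptotic behavior for the vibrating string with a moving boundary, J. Math. Anal. Appl. 174 (1993), 67-87.

\item"{[CS]}" Y. Colin de Verdi\`ere and L. Saint-Raymond, Attractors for two-dimensional waves with homogeneous Hamiltonians of degree 0, Comm. Pure Appl. Math. 73 (2020), 421-462.

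\item"{[DH1]}" M. Dafermos and G. Holzegel, Dynamic instability of solitons in $4+1$ dimensional gravity with negative cosmological constant, unpublished note, 2006.

\item"{[DH2]}" M. Dafermos and G. Holzegel, On the nonlinear stability of higher-dimensional triaxial Bianchi IX black holes, arXiv: gr-qc/0510051.

\item"{[KM]}" C. Kehle and G. Moschidis, Weakly turbulent dynamics on Schwarzschild-AdS black hole spacetimes, arXiv: 2604.12118.

\item"{[M1]}" G. Moschidis, A proof of the instability of AdS for the Einstein-null dust system with an inner mirror, Anal. PDE 13 (2020), 1671-1754.

\item"{[M2]}" G. Moschidis, A proof of the instability of AdS for the Einstein-massless Vlasov system, Invent. Math. 231 (2023), 467-672.

\item"{[Me]}" G. M\'etivier, ``Para-differential calculus and applications to the Cauchy problem for nonlinear systems", Edizioni della Normale, Pisa, 2008.

\item"{[MM]}" A. Maspero and F. Murgante, One dimensional energy cascades in a fractional quasilinear NLS, preprint, 2024.

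\item"{[Q]}" J. Qing, On the uniqueness of AdS space-time in higher dimensions, Ann. Henri Poincar\'e 5 (2004), 245-260.

\item"{[Wa]}" X. Wang, Uniqueness of AdS space-time in any dimension, arXiv: math.DG/0210165.
\endroster
\enddocument
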